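\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{reminder}[theorem]{Reminder}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\be}{\begin{enumerate}[\upshape (i)]}
\newcommand{\ee}{\end{enumerate}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\Ac}{\mathrm{Ac}}
\newcommand{\Tors}{\mathrm{Tors}}
\newcommand{\op}{^{\mathrm{op}}}
\newcommand{\id}{\mathrm{id}}
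\newcommand{\hrt}{^{\heartsuit}}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\fib}{fib}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Bounded $t$--structures from the vanishing of $K_{-1}$]
{Bounded $t$--structures from the vanishing of $K_{-1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Antieau, Gepner and Heller, a bounded $t$--structure
forces $K_{-1}$ to vanish.

We prove a converse. A smooth and proper dg category over an
algebraically closed field has $K_{-1}=0$ if and only if it is an
admissible subcategory of an Ext-finite category with a bounded
$t$--structure. More generally, a functor between smooth and proper
categories factors through a bounded $t$--structure if and only if it
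is zero on $K_{-1}$.
\end{abstract}

\subjclass[2020]{Primary 18G80, secondary 14F08, 14A22, 19D35}
\keywords{Bounded $t$--structures, negative $K$--theory, smooth and
proper dg categories}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

A bounded $t$--structure, in the sense of Be{\u\i}linson, Bernstein
and Deligne~\cite{BBD}, ties a triangulated category to an abelian
one: each object is built from finitely many shifts of objects of the
heart. The first general test for the existence of such a structure
is due to Antieau, Gepner and Heller~\cite[Theorem~1.1]{AGH}. If a
small stable $\infty$--category $\cD$ has a bounded $t$--structure,
then $K_{-1}(\cD)=0$.

Singularities are a second obstacle. Neeman~\cite{N1} proved that the
perfect complexes on a finite-dimensional noetherian scheme have a
bounded $t$--structure only when the scheme is regular. Since
$K_{-1}$ vanishes for plenty of singular schemes, he asked, in the
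introduction to~\cite{N1}, for the remaining obstructions in a setting
wider than schemes.

We take up this question for smooth and proper dg categories, the
noncommutative counterparts of smooth projective varieties. Here there
are no singularities, and we show that $K_{-1}$ is then the only
obstruction to embedding the category admissibly in one with a bounded
$t$--structure.

\begin{theorem}\label{T1}
Let $\cC$ be a smooth and proper dg category over an algebraically
closed field. The following are equivalent.
\be
\item $K_{-1}(\cC)=0$.
\item $\cC$ is an admissible subcategory of an Ext-finite dg category
with a bounded $t$--structure of finite cohomological dimension.
\item $\cC$ is a retract of a small stable $\infty$--category with a
bounded $t$--structure.
\ee
\end{theorem}

The implication (ii)$\Rightarrow$(iii) is formal, and
(iii)$\Rightarrow$(i) is the theorem of Antieau, Gepner and Heller.
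The content is in (i)$\Rightarrow$(ii), where an abelian category has
to be manufactured from the vanishing of one group. We obtain it from
a theorem about functors.

\begin{theorem}\label{T2}
Let $F:\cC\to\cC'$ be a functor between smooth and proper dg
categories over an algebraically closed field. Then $F$ factors
through a dg category with a bounded $t$--structure if and only if
$K_{-1}(F):K_{-1}(\cC)\to K_{-1}(\cC')$ is zero.
\end{theorem}

It follows at once that, for these categories, no functorial
obstruction sees more than $K_{-1}$ does.

\begin{corollary}\label{C3}
Let $H$ be any functor, from dg categories up to Morita equivalence to
abelian groups, which vanishes on the categories with a bounded
$t$--structure. With $F$ as in Theorem~\ref{T2}, if $K_{-1}(F)=0$ then
$H(F)=0$. In particular $K_{-1}(\cC)=0$ implies $H(\cC)=0$.
\end{corollary}

\begin{remark}
Theorem~\ref{T1} can be compared with Orlov's
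question~\cite{Orlov}, whether a smooth and proper category is
admissible in the derived category of a smooth projective variety.
Condition (ii) keeps the homological properties of coherent sheaves on
such a variety, namely finite-dimensional Ext groups that vanish above
a fixed degree, and drops the variety. The theorem settles this
version of the embedding problem.

We do not claim that $\cC$ itself has a bounded $t$--structure, nor
that the ambient category in (ii) is smooth or finitely generated.
\end{remark}

The proof passes through the 2--periodic category
$\cC\otimes k[u^{\pm1}]$. An object of this category has a
\emph{lattice} if it comes from $\cC\otimes k[u]$, and $K_{-1}$
measures the failure of lattices to exist. There are two steps.
\be
\item If $K_{-1}(F)=0$, then the images under $F$ of all the periodic
objects can be given lattices simultaneously, by an additive functor.
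This is Theorem~\ref{Tlat}. It depends on a d\'evissage theorem with
coefficients in a smooth and proper category, Theorem~\ref{Tdev}.
\item This additive functor need not be exact. Its failure to be exact
is a functor to $\cC'$, defined on a category with a bounded
$t$--structure. The class of $F$ in $K_0$ factors through that
category, and finitely many gluings turn this into a factorization of
$F$.
\ee
Section~\ref{Smain} carries out (ii) and deduces the theorems above.
Step (i) occupies Sections~\ref{Sdev} and~\ref{Slat}.

The work that grew out of~\cite{N1}, for example \cite{BCRPZ} and
\cite{CCZ}, gives further necessary conditions for a bounded
$t$--structure; see~\cite{N3} for the background. In the direction of
existence, Kuznetsov, Liu and Perry~\cite{KLP} induce $t$--structures
on semiorthogonal components from an ambient category. Our problem is
to produce the ambient category, and we know of no earlier converse to
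the theorem of Antieau, Gepner and Heller.

Several of our tools are borrowed. The category of acyclic complexes
in Lemma~\ref{Lac} is a variant of the one in Neeman~\cite{N2} and
Klemenc~\cite{Kl}. Applying Thomason's classification of dense
subcategories to bimodules is an idea of Efimov~\cite{Ef1}, and gluing
to obtain full embeddings goes back to Kuznetsov and Lunts~\cite{KL}
and Orlov~\cite{Orlov}. D\'evissage for coconnective algebras, without
coefficients, is due to Burklund and Levy~\cite{BL}; see also the
coconnectivity estimates of Efimov~\cite{Ef2}.
Construction~\ref{Cjames} follows Land and Tamme~\cite{LT}.

\section{Notation and conventions}

We fix an algebraically closed field $k$. A \emph{category} is a
small, idempotent-complete, $k$--linear stable $\infty$--category, or
equivalently a dg category up to Morita equivalence. Functors are
exact and $k$--linear unless we say otherwise, and $\Fun(\cA,\cB)$ is
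the category they form. Tensor products and Verdier quotients are
idempotent-completed. A \emph{localization sequence} is one of the
form $\cA\to\cB\to\cB/\cA$; tensoring with a category preserves these.
For a dg algebra $B$ we abbreviate $\cA\otimes\Perf(B)$ to
$\cA\otimes B$.

The shift is $\Sigma$ and gradings are cohomological. We write
$\hom(x,y)$ for the complex of morphisms and $\Hom(x,y)$ for its
$H^0$. A complex \emph{is $\geq n$} if its cohomology vanishes in
degrees $<n$. A category is \emph{Ext-finite} if every $\hom(x,y)$ has
finite-dimensional total cohomology. The heart of a $t$--structure on
$\cD$ is $\cD\hrt$. The $t$--structure has \emph{finite cohomological
dimension} if, for some $N$, we have $\Hom(x,\Sigma^iy)=0$ for all
$x,y\in\cD\hrt$ and all $i>N$.

We say that $\cE$ is \emph{glued from} its thick subcategories $\cE_1$
and $\cE_2$ if $\hom(\cE_2,\cE_1)=0$, and each $X\in\cE$ lies in a
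triangle $X_2\to X\to X_1$ with $X_i\in\cE_i$.

\begin{notation}\label{Ncomma}
Given functors $f:\cA\to\cE$ and $g:\cB\to\cE$, the category
$(f\downarrow g)$ has objects $(a,b,\alpha:fa\to gb)$, and
\[
\hom\big((a,b,\alpha),(a',b',\alpha')\big)=
\fib\big(\hom(a,a')\oplus\hom(b,b')\to\hom(fa,gb')\big).
\]
It is glued from $\cA=\{(a,0,0)\}$ and $\cB=\{(0,b,0)\}$, and the
morphisms from $a$ to $b$ are $\Sigma^{-1}\hom(fa,gb)$. Taking the
cone of $\alpha$ is a functor $(f\downarrow g)\to\cE$.
\end{notation}

\section{A reminder about smooth and proper categories, and about
$K$--theory}

\begin{reminder}\label{Rsp}
Let $\cC$ be smooth and proper. It has a classical generator $G$, and
it is dualizable with dual $\cC\op$; see \cite{BGT,TV}. Thus, for
every category $\cD$,
\[
\Fun(\cC,\cD)=\cC\op\otimes\cD\qquad\text{and}\qquad
\cC\otimes\cD=\Fun(\cC\op,\cD).
\]
We will use the following consequences.
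\be
\item $\Fun(\cC,\cD)$ is generated, as a thick subcategory, by the
functors $\hom(G,-)\otimes d$ with $d\in\cD$.
\item Functors from $\cC$ or $\cC\op$ to $\Perf(k)$ are representable.
Hence a fully faithful functor from $\cC$ to an Ext-finite category
has both adjoints, meaning that its image is admissible.
\item $\cC\otimes(-)$ commutes with limits of categories, in
particular with products.
\ee
\end{reminder}

\begin{reminder}\label{RK}
Let $K$ be nonconnective $K$--theory, and put
$K^\cC(\cD)=K(\cC\otimes\cD)$.
\be
\item $K^\cC$ takes localization sequences to fibre sequences, is
additive, and commutes with filtered colimits~\cite{BGT}.
\item The spectrum $\Sigma K^\cC(\cD)$ is naturally a retract of
$K^\cC(\cD\otimes k[t^{\pm1}])$. This is Bass's fundamental theorem;
see~\cite{Sau}.
\item $K$ commutes with infinite products of categories~\cite{KW}. If
$\cC$ is smooth and proper then so does $K^\cC$, by
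Reminder~\ref{Rsp}(iii).
\item Let $\mathcal S$ be a strictly full triangulated subcategory of
$\cD$ which is \emph{dense}: every object of $\cD$ is a summand of one
of $\mathcal S$. Then $X\in\mathcal S$ if and only if $[X]$ is in the
image of $K_0(\mathcal S)\to K_0(\cD)$. This is
Thomason~\cite[Theorem~2.1]{Th}.
\item By (i) and (iv), an object $X\in\cB/\cA$ lifts to $\cB$ if and
only if its boundary $\partial[X]\in K_{-1}(\cA)$ vanishes.
\ee
\end{reminder}

We add three easy lemmas. Call a collection of objects $X\in\cC$
\emph{bounded} if the cohomology of the complexes $\hom(G,X)$ lies in
a finite range of degrees independent of $X$.

\begin{lemma}\label{Lbdd}
Let $\cC$ be smooth and proper, and let $X,X'$ range over a bounded
collection.
\be
\item If $\Phi:\cC\to\cD$ is a functor and $\cD$ has a bounded
$t$--structure, the objects $\Phi X$ all lie in one $\cD^{[-a,a]}$.
\item The cohomology of $\hom(X,X')$ lies in a fixed finite range of
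degrees.
\ee
\end{lemma}

\begin{proof}
The functors $\Phi$ satisfying (i) form a thick subcategory containing
every $\hom(G,-)\otimes d$. The endofunctors $E$ of $\cC$, for which
$\hom(EX,X')$ lies in a fixed range, form a thick subcategory
containing $\hom(G,-)\otimes G$. Now apply Reminder~\ref{Rsp}(i).
\end{proof}

\begin{definition}
A category is \emph{tame} if it is Ext-finite and is equipped with a
bounded $t$--structure of finite cohomological dimension.
\end{definition}

\begin{lemma}\label{Lglue}
Let the Ext-finite category $\cE$ be glued from tame categories
$\cE_1$ and $\cE_2$. Assume that the cohomology of $\hom(x_1,x_2)$,
for $x_i\in\cE_i\hrt$, lies in a fixed finite range. Then $\cE$ is
tame, with a heart whose objects are extensions of objects in fixed
shifts of $\cE_1\hrt$ and $\cE_2\hrt$.
\end{lemma}

\begin{proof}
This is the gluing of~\cite[Lemma~2.1]{CP}. Shift the $t$--structure
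on $\cE_2$ until all the $\hom(x_1,x_2)$ are $\geq1$. Let
$\cE^{\leq0}$ consist of the $X$ with $X_i\in\cE_i^{\leq0}$ for
$i=1,2$, and define $\cE^{\geq0}$ in the same way. As
$\hom(\cE_1^{\leq0},\cE_2^{\geq1})$ is $\geq2$, we have
$\Hom(\cE^{\leq0},\cE^{\geq1})=0$. For the same reason the map
$\Sigma^{-1}X_1\to X_2$ with cone $X$ restricts to a map
$\Sigma^{-1}\tau^{\leq0}X_1\to\tau^{\leq0}X_2$, whose cone is the
required truncation of $X$. The remaining assertions are clear.
\end{proof}

\begin{lemma}\label{Lswindle}
Let $\widehat\cN$ be a category with a $t$--structure, and let
$\cN^-\supset\widehat\cN^{\leq0}$ and
$\cN^+\supset\widehat\cN^{\geq0}$ be thick subcategories. Assume that
each of $\cN^\pm$ has an endofunctor $S$ with
$S\cong\id\oplus\Sigma^{\mp2}S$. Then there is an equivalence
\[
K^\cC(\cN^-\cap\cN^+)\cong\Sigma^{-1}K^\cC(\widehat\cN),
\]
natural for functors respecting the subcategories $\cN^\pm$.
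\end{lemma}

\begin{proof}
Put $\cN=\cN^-\cap\cN^+$. A map $X\to Y$, with $X\in\cN^-$ and
$Y\in\cN^+$, factors through the pushout of
$X\leftarrow\tau^{\leq0}X\to\tau^{\leq0}Y$. This pushout is an
extension of $\tau^{\geq1}X$ and $\tau^{\leq0}Y$, and both lie in
$\cN$. Hence $\cN^+/\cN\to\widehat\cN/\cN^-$ is fully faithful, and
truncation shows that it is an equivalence. Additivity applied to $S$
gives $K^\cC(\cN^\pm)=0$. The two localization sequences now give the
result.
\end{proof}

\section{The proofs of Theorems~\ref{T1} and~\ref{T2}}\label{Smain}

Let $\cC$ and $\cC'$ be smooth and proper, with generators $G$ and
$G'$. We call a functor $F:\cC\to\cC'$ \emph{tame} if it factors as
$\cC\xrightarrow{\Phi}\cD\xrightarrow{\rho}\cC'$, where $\cD$ is tame
and the collection $\rho(\cD\hrt)$ is bounded.

\begin{lemma}\label{Ldense}
The following hold.
\be
\item Whether $F$ is tame depends only on
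$[F]\in K_0(\Fun(\cC,\cC'))$.
\item The endofunctor $\id\oplus\Sigma$ of $\cC$ factors through an
Ext-finite category with a full exceptional collection.
\ee
\end{lemma}

\begin{proof}
Let $\eta:\rho_1\Phi_1\to\rho_2\Phi_2$ be a morphism of tame functors.
Its cone is the composite
\[
\cC\xrightarrow{(\Phi_1,\Phi_2,\eta)}(\rho_1\downarrow\rho_2)
\xrightarrow{\cone}\cC'.
\]
By Lemmas~\ref{Lbdd}(ii) and~\ref{Lglue} the middle category is tame,
and the second functor takes its heart to a bounded collection. Shifts
of tame functors are tame, so the tame functors form a triangulated
subcategory of $\Fun(\cC,\cC')$. It contains the functors
$\hom(G,-)\otimes c$, which factor through $\Perf(k)$, and is
therefore dense. Reminder~\ref{RK}(iv) gives (i).

By the same argument the functors that factor as in (ii) form a dense
triangulated subcategory of $\Fun(\cC,\cC)$. The class of
$\id\oplus\Sigma$ is zero, which gives (ii).
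\end{proof}

Next we build the category through which the class of $F$ will factor.

\begin{construction}\label{CP}
Put $R=k[u]$ and $L=k[u^{\pm1}]$, with $u$ in degree $-2$. There is a
localization sequence $\Tors\to\Perf(R)\to\Perf(L)$, where $\Tors$
consists of the $R$--modules with finite-dimensional total cohomology.
Let $\omega:\Tors\to\Perf(k)$ be the forgetful functor. Functors such
as $F$ and $\hom(G,-)$ keep their names after tensoring with $R$ or
$L$.

Consider the dg category with the same objects as $\cC\otimes L$, and
with morphism complexes $\tau^{\leq0}\hom(M,M')$. Let $\cP$ be its
category of perfect right modules. It is generated by the modules
\[
y(M)=\tau^{\leq0}\hom(-,M),\qquad M\in\cC\otimes L,
\]
and there is a functor $q:\cP\to\cC\otimes L$ with $qy(M)=M$. Modules
over a dg category in degrees $\leq0$ can be truncated objectwise, and
here their cohomology modules are $k$--linear functors on the homotopy
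category of $\cC\otimes L$. We let $\Ac$ be the category of modules
with finitely many nonzero cohomology modules, all finitely presented.
\end{construction}

\begin{lemma}\label{Lac}
The category $\Ac$ is tame, and
$\Ac\to\cP\xrightarrow{q}\cC\otimes L$ is a localization sequence.
\end{lemma}

\begin{proof}
Finitely presented functors on a triangulated category are closed
under kernels, cokernels and extensions. Hence $\Ac$ has a bounded
$t$--structure, with these functors as its heart. An object
$d\in\Ac\hrt$ is the cokernel of $\Hom(-,f)$ for some $f:M'\to M$. If
$M''$ is the fibre of $f$, the long exact sequence shows that $d$ is
the total cofibre of
\begin{equation}\label{Eres}
y(M'')\longrightarrow y(M')\longrightarrow y(M).
\end{equation}
Thus $d\in\cP$ and $q(d)=0$. Moreover, for $d'\in\Ac\hrt$, the complex
$\hom(d,d')$ is built from the finite-dimensional spaces $d'(M)$,
$d'(M')$, $d'(M'')$ in degrees $0,1,2$. So $\Ac$ is tame.

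For $r\geq0$ we have $\tau^{\leq-r}y(M)=\Sigma^ry(\Sigma^{-r}M)$, and
this maps isomorphically to $y(M)$ in $\cP/\Ac$. In the quotient the
objects $y(M)$ are therefore closed under shifts, and it suffices to
show that
\[
q:\Hom_{\cP/\Ac}\big(y(M),y(M')\big)\longrightarrow\Hom(M,M')
\]
is bijective. It is plainly surjective. Take a fraction
$y(M)\leftarrow Z\to y(M')$. The cone of $Z\to y(M)$ is bounded, so
$\tau^{\leq-r}y(M)\to y(M)$ lifts to $Z$ for large $r$. We may
therefore take $Z=\Sigma^ry(\Sigma^{-r}M)$. By Yoneda's lemma $q$ maps
$\Hom_\cP(Z,y(M'))$ bijectively to $\Hom(M,M')$, and injectivity
follows.
\end{proof}

For a functor $X$ defined on $\cP$ we write $X(M)$ in place of
$X(y(M))$. Given an integer $a\geq0$, an $R$--module $V$ is said to
have \emph{width $\leq a$} if $H^iV=0$ for $i>a$, and
$u:H^iV\to H^{i-2}V$ is bijective for $i<-a$. The key result is the
following.

\begin{theorem}\label{Tlat}
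Assume that $K_{-1}(F)=0$. Then there is a functor
$Y:\cP\to\cC'\otimes R$ with $Y[u^{-1}]\cong Fq$, and an integer $a$
such that $\hom(G',Y(M))$ has width $\leq a$ for every
$M\in\cC\otimes L$.
\end{theorem}

The proof is in Section~\ref{Slat}. Granting it for now, we derive the
results of the introduction.

\begin{proof}[Proof of Theorem~\ref{T2}]
The ``only if'' part is \cite[Theorem~1.1]{AGH}. Assume that
$K_{-1}(F)=0$. We will prove that $F$ is tame.

Theorem~\ref{Tlat} supplies the upper half of a diagram of
localization sequences
\[\xymatrix@R-6pt{
\Ac\ar[r]\ar[d]_Y&\cP\ar[r]^-q\ar[d]_Y&\cC\otimes L\ar[d]^F\\
\cC'\otimes\Tors\ar[r]&\cC'\otimes R\ar[r]&\cC'\otimes L\\
\cC\otimes\Tors\ar[r]\ar[u]^F&\cC\otimes R\ar[r]\ar[u]^F&
\cC\otimes L\ar[u]_F
}\]
Put $\rho=\omega Y:\Ac\to\cC'$.

We first check that $\rho(\Ac\hrt)$ is bounded. Let
$X=\hom(G',Y(-))$. Each $X(M)$ lies in degrees $\leq a$, and each
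$\fib\big(X(M)\to X(M)[u^{-1}]\big)$ is $\geq-a$. For $d\in\Ac\hrt$ we
have $X(d)[u^{-1}]=0$. So \eqref{Eres} confines the cohomology of
$X(d)=\hom(G',\rho d)$ to the degrees $[-a-2,a]$.

Now apply $\Fun(\cC,-)=\cC\op\otimes(-)$ to the diagram; the rows
remain localization sequences. The functor
$(-)\otimes k:\cC\to\cC\otimes\Tors$ has class zero in
$K_0(\Fun(\cC,\cC\otimes R))$, because $k$ is the cone of
$u:\Sigma^2R\to R$. Its class is therefore the boundary, for the
bottom row, of some
\[
z\in K_1\big(\Fun(\cC,\cC\otimes L)\big).
\]
The boundary of $z$ for the top row is the class of a functor
$\Phi:\cC\to\Ac$. Computing the boundary of $Fz$ in two ways gives
$[Y\Phi]=[F\otimes k]$, and applying $\omega$ gives
$[\rho\Phi]=[F]$. The functor $\rho\Phi$ is tame, hence so is $F$ by
Lemma~\ref{Ldense}(i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Only (i)$\Rightarrow$(ii) needs proof. By the argument just given the
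identity of $\cC$ is tame. Choose
$\cC\xrightarrow{\Phi}\cD\xrightarrow{\rho}\cC$ accordingly, with
$\rho\Phi\cong\id$. Applying $\rho$ defines functors from
$(\id_\cD\downarrow\Phi)$ and from $(\Phi\downarrow\id_\cD)$ to the
arrow category of $\cC$, and we put
\[
\cE=(\id_\cD\downarrow\Phi)\times_{(\id_\cC\downarrow\id_\cC)}
(\Phi\downarrow\id_\cD).
\]
The category $\cC$ maps compatibly to the three terms on the right,
taking $X$ to $(\Phi X,X,\id)$, to $(X,X,\id)$ and to
$(X,\Phi X,\id)$. All three functors are fully faithful, by the
formula in Notation~\ref{Ncomma}. Hence so is $\cC\to\cE$. As $\cE$ is
Ext-finite, Reminder~\ref{Rsp}(ii) shows that $\cC$ is admissible in
it.

An object of $\cE$ consists of $d,d'\in\cD$, maps
$\alpha:d\to\Phi\rho d'$ and $\beta:\Phi\rho d\to d'$, and a homotopy
$\rho\alpha\simeq\rho\beta$. Thus $\cE$ is glued from the subcategories
$\{d'=0\}$ and $\{d=0\}$, each equivalent to $\cD$. The morphisms from
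$d$ in the first to $d'$ in the second are
\[
\Sigma^{-1}\Big(\hom(d,\Phi\rho d')\times_{\hom(\rho d,\rho d')}
\hom(\Phi\rho d,d')\Big).
\]
Let $d,d'$ range over $\cD\hrt$. By Lemma~\ref{Lbdd}, and because $\cD$
has finite cohomological dimension, the three complexes displayed lie
in a fixed range of degrees. Lemma~\ref{Lglue} shows that $\cE$ is
tame.
\end{proof}

\section{D\'evissage, with smooth and proper coefficients}\label{Sdev}

In this section $\cC$ is any smooth and proper category. Our goal is

\begin{theorem}\label{Tdev}
Let $J$ be a set and put $A=k^J$. Let $\Lambda$ be a dg algebra with
$H^i\Lambda=0$ for $i<0$ and $H^0\Lambda=A$. Then the map
$A=\tau^{\leq0}\Lambda\to\Lambda$ induces an equivalence
$K(\cC\otimes A)\to K(\cC\otimes\Lambda)$.
\end{theorem}

Quillen's d\'evissage does not apply, since $\cC$ has been given no
$t$--structure. We first treat functors that are fully faithful in a
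very large range of degrees, and then shrink the range.

\begin{definition}
For a functor $\ph:\cN\to\cN'$ put
\[
c_\ph(x,y)=\cone\big(\hom(x,y)\to\hom(\ph x,\ph y)\big),
\]
and let $Q(\ph)$ be the cofibre of $K^\cC(\cN)\to K^\cC(\cN')$.

Let $n\geq1$. We call $\ph$ \emph{$n$--good} if its image generates
$\cN'$ as a thick subcategory, and $\cN$ has a bounded $t$--structure
for which $c_\ph(x,y)$ is $\geq n$ whenever $x,y\in\cN\hrt$. We call
$\ph$ \emph{stably $n$--good} if
$\ph\otimes k[t_1^{\pm1},\dots,t_r^{\pm1}]$ is $n$--good for every
$r\geq0$.
\end{definition}

Recall that a bounded $t$--structure on $\cN$ extends to the
ind-completion $\Ind(\cN)$, with truncations that commute with
filtered colimits; see \cite[Section~2]{AGH}. The next lemma is in
\cite{BL}, and we include the short proof.

\begin{lemma}\label{Lheart}
If $\ph$ is $n$--good, then the closure of $\ph(\cN\hrt)$ under
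extensions is the heart of a bounded $t$--structure on $\cN'$. If
$n\geq2$ then $\ph$ is an equivalence on hearts.
\end{lemma}

\begin{proof}
The functor $\ph$ is fully faithful on $\cN\hrt$, and
$\cA=\ph(\cN\hrt)$ has no negative Ext groups. An object of
$\cA\star\Sigma^i\cA$ is the cone of a map $\Sigma^{i-1}a\to a'$. This
map vanishes if $i>1$, and comes from $\cN\hrt$ if $i=1$. Hence
$\cA\star\Sigma^i\cA\subset\Sigma^i\cA\star\cA$ for all $i>0$. Any
iterated extension of shifts of objects of $\cA$ can therefore be
rearranged so that the shifts decrease. This yields the bounded
$t$--structure on the triangulated hull of $\cA$. The hull is then
idempotent-complete~\cite{LC}, so it equals $\cN'$. If $n\geq2$ then
$\ph$ is bijective on $\mathrm{Ext}^1$, and $\cA$ is already closed
under extensions.
\end{proof}

\begin{lemma}\label{Lasym}
For each integer $j$ there is an $n$ such that $\pi_jQ(\ph)=0$ for
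every $n$--good functor $\ph$.
\end{lemma}

\begin{proof}
Take any sequence $\ph_n:\cN_n\to\cN'_n$, $n\geq2$, with $\ph_n$ being
$n$--good. It suffices to show that $\pi_jQ(\ph_n)=0$ for almost all
$n$. Write $\prod^b\cN_n$ for the category of sequences that lie in
$\prod\cN_n^{[-a,a]}$ for some $a$. We claim that
\begin{equation}\label{Eprod}
K^\cC\big(\textstyle\prod^b\cN_n\big)\longrightarrow
\prod K^\cC(\cN_n)
\end{equation}
is an equivalence.

Let $\widehat\cN_n\subset\Ind(\cN_n)$ consist of those countable
colimits of objects of $\cN_n$ whose cohomology objects all lie in
$\cN_n\hrt$. Lemma~\ref{Lswindle} applies both to $\widehat\cN_n$ and
to $\prod\widehat\cN_n$. In each case we let $\cN^-$ and $\cN^+$
consist of the objects bounded above and bounded below, with the
endofunctors $\bigoplus_{i\geq0}\Sigma^{2i}$ and
$\bigoplus_{i\geq0}\Sigma^{-2i}$. The intersections $\cN^-\cap\cN^+$
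are $\cN_n$ and $\prod^b\cN_n$. Thus \eqref{Eprod} is a shift of the
map $K^\cC(\prod\widehat\cN_n)\to\prod K^\cC(\widehat\cN_n)$, which is
an equivalence by Reminder~\ref{RK}(iii). This proves the claim, and
it holds equally for the $\cN'_n$.

Now divide by the sequences of finite support, and consider
\[
\textstyle\prod^b\cN_n\big/\bigoplus\cN_n\longrightarrow
\prod^b\cN'_n\big/\bigoplus\cN'_n .
\]
If $x_n,y_n\in\cN_n^{[-a,a]}$ then $c_{\ph_n}(x_n,y_n)$ is
$\geq n-2a$, so this functor is fully faithful. By Lemma~\ref{Lheart}
its image contains every sequence of objects in the hearts, and these
generate. It is therefore an equivalence. Together with \eqref{Eprod}
this shows that $\bigoplus Q(\ph_n)\to\prod Q(\ph_n)$ is an
equivalence. On $\pi_j$ that is the assertion we want.
\end{proof}

\begin{construction}\label{Cjames}
Let $\ph:\cN\to\cN'$ be $n$--good. Define functors
$\cN\to(\ph\downarrow\ph)$ by
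\[
i_1x=(x,0,0),\qquad i_2x=(0,x,0),\qquad\delta x=(x,x,\id).
\]
They fit in a triangle $i_2\to\delta\to i_1$. Let $\cK$ be the thick
subcategory generated by the image of $\delta$, and put
$\cN_1=(\ph\downarrow\ph)/\cK$. The functor $i_2$ induces
$\psi:\cN\to\cN_1$, whose image generates. The cone functor kills
$\cK$, and induces $\ph_1:\cN_1\to\cN'$ with $\ph_1\psi=\ph$.
\end{construction}

\begin{lemma}\label{Ljames}
In Construction~\ref{Cjames} the following hold.
\be
\item The functor $\delta:\cN\to\cK$ is $(n+1)$--good, and
$Q(\psi)\cong\Sigma Q(\delta)$.
\item For $x,y\in\cN$, every morphism $\ph x\to\ph y$ lifts to a
morphism $\psi x\to\psi y$. Every morphism $x\to y$ killed by $\ph$ is
killed by $\psi$.
\item The functors $\psi$ and $\ph_1$ are $n$--good.
\ee
\end{lemma}

\begin{proof}
The formula of Notation~\ref{Ncomma} gives, naturally in $x$ and $w$,
\begin{equation}\label{Ehoms}
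\begin{split}
\hom(\delta x,\delta w)&=\hom(x,w)\oplus\Sigma^{-1}c_\ph(x,w),\\
\hom(\delta x,i_2w)&=\hom(i_1x,\delta w)=\Sigma^{-1}c_\ph(x,w),\\
\hom(i_2x,\delta w)&=\hom(x,w).
\end{split}
\end{equation}

(i) By the first line $\delta$ is $(n+1)$--good. The spectrum
$Q(\psi)$ is $K^\cC(\ph\downarrow\ph)$ modulo both $K^\cC(\cK)$ and
$i_2K^\cC(\cN)$. Dividing by the latter first, we see that $Q(\psi)$
is the cofibre of the map $K^\cC(\cK)\to K^\cC(\cN)$ induced by the
first projection. This map is a retraction of $\delta$, so its cofibre
is $\Sigma Q(\delta)$.

(ii) The cone functor maps $\hom(\Sigma^{-1}i_1x,i_2y)$ isomorphically
to $\hom(\ph x,\ph y)$, and $\Sigma^{-1}i_1x\to i_2x$ becomes
invertible in $\cN_1$. We obtain a section
\[
s:\hom(\ph x,\ph y)\longrightarrow\hom(\psi x,\psi y)
\]
of $\ph_1$, satisfying $s\ph=\psi$ on $\hom(x,y)$. This proves (ii).

(iii) Pass to ind-completions, where \eqref{Ehoms} holds for all
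$w\in\Ind(\cN)$ and $\delta$ has a colimit-preserving right adjoint
$\delta^R$. Let $x,y\in\cN\hrt$. Taking extensions and filtered
colimits we see that
\begin{equation}\label{Eest}
w\in\Ind(\cN)^{\geq a}\quad\Longrightarrow\quad
c_\ph(x,w)\text{ is }\geq a+n.
\end{equation}
Define inductively
\[
Z_0=i_2y,\qquad w_m=\delta^RZ_m,\qquad
Z_{m+1}=\cone(\delta w_m\to Z_m),
\]
and let $Z$ be the colimit of the $Z_m$. The map
$\delta^R\delta w_m\to w_m$ is a retraction of the unit of adjunction.
Hence $w_m\to w_{m+1}$ vanishes and $\delta^RZ=0$. Thus $Z$ is the
localization of $i_2y$ away from $\cK$, and $\hom(\psi x,\psi y)$ may
be computed either as $\hom(i_2x,Z)$ or as
$\hom(\Sigma^{-1}i_1x,Z)$.

By \eqref{Ehoms} we have $\hom(x,w_0)=\Sigma^{-1}c_\ph(x,y)$ and
$\hom(x,w_{m+1})=c_\ph(x,w_m)$. This holds for every $x\in\cN\hrt$, so
\eqref{Eest} shows inductively that $w_m\in\Ind(\cN)^{\geq n+1}$.

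The cone of $Z_0\to Z$ is filtered with quotients $\Sigma\delta w_m$.
Therefore $c_\psi(x,y)$ is filtered with quotients
$\hom(i_2x,\Sigma\delta w_m)=\Sigma\hom(x,w_m)$, which are $\geq n$.
So $\psi$ is $n$--good. Similarly $\cone(s)$ is filtered with
quotients
\[
\hom(\Sigma^{-1}i_1x,\Sigma\delta w_m)=\Sigma c_\ph(x,w_m),
\]
which are $\geq2n$. Hence
$c_{\ph_1}(\psi x,\psi y)=\Sigma\cone(s)$ is $\geq2n-1\geq n$. By
Lemma~\ref{Lheart} the objects $\psi x$ generate a heart in $\cN_1$
under extensions, and so $\ph_1$ is $n$--good.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tdev}]
Fix $j$. We show, by descending induction on $n\geq1$, that
$\pi_jQ(\ph)=0$ for all stably $n$--good $\ph$. For large $n$ this is
Lemma~\ref{Lasym}.

Assume it known for $n+1$, and let $\ph$ be stably $n$--good.
Repeating Construction~\ref{Cjames} gives a sequence
$\cN=\cN_0\to\cN_1\to\cN_2\to\cdots$ mapping to $\cN'$. Its colimit is
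$\cN'$, by Lemma~\ref{Ljames}(ii). Hence $Q(\ph)$ has an exhaustive
increasing filtration with quotients $\Sigma Q(\delta_i)$, where
$\delta_i$ is the functor $\delta$ of the $i$th step. The construction
commutes with tensoring by a Laurent polynomial ring, as one checks on
the generators $i_1x$ and $i_2x$. So each $\delta_i$ is stably
$(n+1)$--good, and so is $\delta_i\otimes k[t^{\pm1}]$. By
Reminder~\ref{RK}(ii) the group $\pi_j\Sigma Q(\delta_i)$ is a summand
of $\pi_jQ(\delta_i\otimes k[t^{\pm1}])$, which vanishes by induction.
Thus $\pi_jQ(\ph)=0$.

It remains to see that $\Perf(A)\to\Perf(\Lambda)$ is stably
$1$--good. The ring $A$ is commutative and von Neumann regular.
Therefore $B=A[t_1^{\pm1},\dots,t_r^{\pm1}]$ is
coherent~\cite[Chapter~7]{Glaz}, and localizing at the primes of $A$
shows that its weak dimension is $\leq r$. So $\Perf(B)$ has a bounded
$t$--structure whose heart is the finitely presented modules. For such
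modules the cone $c(x,y)$ is
$\hom_B\big(x,\,y\otimes^{\mathbf L}_A\tau^{\geq1}\Lambda\big)$. It is
$\geq1$ because $y$ is flat over $A$.
\end{proof}

\section{Proof that lattices can be chosen functorially}\label{Slat}

We return to the notation of Section~\ref{Smain}, and assume that
$K_{-1}(F)=0$.

The homotopy category of $\cC\otimes L$ is idempotent-complete with
finite-dimensional Hom spaces, so it is Krull--Schmidt. Let $I$ be a
set of representatives for its indecomposable objects. Choose subsets
$\emptyset=I_0\subset I_1\subset\cdots$ with union $I$, such that the
rank of the $L$--module $\hom(G,M)$ is bounded on each $I_n$. If $k$
is countable then so is $I$, and in that case we take the $I_n$ to be
finite. By Reminder~\ref{Rsp}(i), every functor $\cC\to\Perf(k)$ has
values of bounded rank on each $I_n$.

We will choose lattices on $I_1,I_2,\dots$ in turn. The next two
lemmas are there to handle infinite $I_n$.

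\begin{lemma}\label{LHS}
For each $n$ there is an $m$ such that any composite of $m$
non-isomorphisms between objects of $I_n$ vanishes.
\end{lemma}

\begin{proof}
By Lemma~\ref{Ldense}(ii) we may factor $\id\oplus\Sigma$ as
$\cC\xrightarrow{\Phi}\Perf(B)\xrightarrow{\rho}\cC$, where $B$ is the
dg endomorphism algebra of a full exceptional collection
$E_1,\dots,E_s$. We may take $B$ to be finite-dimensional: the
collection is directed, so the bar--cobar resolution of a minimal
$A_\infty$--model is finite-dimensional (compare \cite{Bod}).

For $M\in I_n$ the object $\Phi M$ is an iterated extension of objects
$E_i\otimes V_i$, where the $V_i$ are $L$--modules of bounded rank. It
is therefore represented by a semiprojective $\mathbb Z/2$--graded dg
$B$--module, of dimension at most some $\ell$ independent of $M$.
Decompose these modules into indecomposables, in the abelian category
of finite-dimensional $\mathbb Z/2$--graded dg modules.

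Let $f_1,\dots,f_m$ be composable non-isomorphisms between objects of
$I_n$, with $m=2^\ell$. Represent the $\Phi f_i$ by chain maps. Their
composite is a sum of composites of matrix entries, indexed by paths
through the indecomposable summands. If a path meets a summand killed
by $\rho$, then $\rho$ kills the corresponding term. Along any other
path no entry is an isomorphism, since
$\rho\Phi f_i=f_i\oplus\Sigma f_i$ lies in the radical of the
Krull--Schmidt category. Such a term vanishes by the Harada--Sai
lemma~\cite{HS}, which says that a composite of $2^\ell-1$
non-isomorphisms between indecomposable modules of length $\leq\ell$
is zero. Hence $\rho\Phi(f_m\cdots f_1)=0$, and so $f_m\cdots f_1=0$.
\end{proof}

\begin{lemma}\label{Lbase}
For $J\subset I_n$ and $A=k^J$, the map
$F:K_{-1}(\cC\otimes A)\to K_{-1}(\cC'\otimes A)$ is zero.
\end{lemma}

\begin{proof}
If $J$ is finite there is nothing to prove, so we may assume $k$
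uncountable. Each local ring $\Omega$ of $A$ is an algebraically
closed field, and is a filtered colimit of direct factors of $A$. As
$\mathrm{Spec}(A)$ is compact, it suffices to prove the lemma with
$\Omega$ in place of $A$.

By~\cite{Toen} smooth and proper categories descend to finitely
generated subfields, and so does the object
$F\in\cC\op\otimes\cC'$. Choose a model $F_0:\cC_0\to\cC'_0$ over a
countable subfield $k_0\subset k$. A class in
$K_{-1}(\cC\otimes\Omega)$ comes from some
$\xi\in K_{-1}(\cC_0\otimes_{k_0}\Omega_0)$, where
$k_0\subset\Omega_0\subset\Omega$ and $\Omega_0$ is countable and
algebraically closed. Embed $\Omega_0$ in $k$ over $k_0$. The map
$K_{-1}(\cC'_0\otimes_{k_0}\Omega_0)\to K_{-1}(\cC')$ is injective,
because $k$ is a union of finitely generated $\Omega_0$--algebras and
each of these has an $\Omega_0$--point. By hypothesis it kills
$F_0\xi$. Hence $F_0\xi=0$.
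\end{proof}

\begin{construction}\label{CT}
We consider three categories of functors $X:\cP\to\Perf(R)$.
\be
\item $\cT^{\mathrm{all}}$ consists of all of them.
\item $\cT^{\mathrm{unif}}$ consists of those for which there is an
$a$ such that every $X(M)$ has width $\leq a$.
\item $\cT$ consists of those for which, given $n$, there is an $a$
such that for $M\in I_n$ the module $X(M)$ has width $\leq a$ and all
its cohomology groups have dimension $\leq a$.
\ee
Inverting $u$ takes the first two to $\Fun(\cP,\Perf(L))$. It takes
$\cT$ to the subcategory $\cT_0$ of functors whose rank is bounded on
each $I_n$. Denote the three kernels by $\Gamma^{\mathrm{all}}$,
$\Gamma^{\mathrm{unif}}$ and $\Gamma$.

In each case we have a localization sequence. Indeed, our functors are
modules over a dg category in degrees $\leq0$, and so can be
truncated objectwise as $R$--modules. The non-exact functor
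$\tau^{\leq0}$ is a section of $X\mapsto X[u^{-1}]$, and the natural
maps
\[
X\longleftarrow\tau^{\leq0}X\longrightarrow
\tau^{\leq0}\big(X[u^{-1}]\big)
\]
have their cones in the kernel. A Verdier quotient is a localization
of $\infty$--categories \cite[Theorem~I.3.3]{NS}, so $\tau^{\leq0}$
induces an inverse equivalence.

By Reminder~\ref{Rsp}, an object of $\cC'\otimes\cT$ is a functor
$Y:\cP\to\cC'\otimes R$ with $\hom(G',Y(-))\in\cT$, and likewise for
the other categories. In particular $Fq\in\cC'\otimes\cT_0$.
Theorem~\ref{Tlat} asserts that $Fq$ lifts to
$\cC'\otimes\cT^{\mathrm{unif}}$.

Finally, let $\Gamma_n\subset\Gamma$ consist of the functors vanishing
on $I_n$, and put $\cT_n=\cT/\Gamma_n$. There are localization
sequences
\begin{equation}\label{Etower}
\Gamma_n/\Gamma_{n+1}\longrightarrow\cT_{n+1}\longrightarrow\cT_n .
\end{equation}
\end{construction}

Fix $n$, and put $J=I_{n+1}-I_n$ and $A=k^J$. For $M\in I$ let $S_M$
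be the simple functor whose value is $k$ at $M$ and zero at the other
indecomposables. Place $S=\bigoplus_{M\in J}S_M$ in degree zero; it is
an object of $\Gamma_n$.

\begin{lemma}\label{Llayer}
The object $S$ generates $\Gamma_n/\Gamma_{n+1}$. Its dg algebra of
endomorphisms $\Lambda$ has $H^i\Lambda=0$ for $i<0$, and evaluation
on $J$ is an isomorphism $H^0\Lambda\to A$.
\end{lemma}

\begin{proof}
The values on $J$ of an object of $\Gamma_n$ lie in a fixed range of
degrees. Modulo $\Gamma_{n+1}$ the object is therefore a finite
extension of shifts of functors $X\in\Gamma_n$ concentrated in degree
zero.

Given such an $X$, let $X_r\subset X$ be the subfunctor generated by
the images of the maps $X(f)$, with $f$ a composite of $r$
non-isomorphisms between objects of $J$. Then $X/X_0\in\Gamma_{n+1}$,
and $X_r=0$ for large $r$ by Lemma~\ref{LHS}. The functor
$W=X_r/X_{r+1}$ is generated by its values on $J$, and kills the
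non-isomorphisms between objects of $J$. So it kills every
non-isomorphism from an indecomposable to an object of $J$. We obtain
a map
\[
W\longrightarrow\bigoplus_{M\in J}W(M)\otimes S_M
\]
which is bijective on $I_{n+1}$. The dimensions of these $W(M)$ are
bounded, so the target is a summand of a finite sum of copies of $S$.
Thus $S$ generates.

A morphism $S\to\Sigma^iS$ in the quotient is a fraction
$S\leftarrow X\to\Sigma^iS$, with the first map invertible on
$I_{n+1}$. We may replace $X$ by $\tau^{\leq0}X$. If $i<0$ the second
map then vanishes. If $i=0$ we may further replace $X$ by $H^0X$, and
a map $H^0X\to S$ is zero once it is zero on $J$. So
$H^0\Lambda\to A$ is injective. It is surjective because $A$ acts on
$S$.
\end{proof}

\begin{lemma}\label{Lstep}
Every lift $Y_n\in\cC'\otimes\cT_n$ of $Fq$ lifts further to
$\cC'\otimes\cT_{n+1}$.
\end{lemma}

\begin{proof}
We have $A\otimes R=\prod_JR$. Hence $\Perf(A\otimes R)$ is the thick
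subcategory of $\prod_J\Perf(R)$ generated by the constant family $R$.
It contains the family $(X(M))_{M\in J}$ for each $X\in\cT$. To see
this take $a$ as in Construction~\ref{CT}(iii). The module
$\tau^{<-a}X(M)$ is free on at most $2a$ generators, in degrees $-a-1$
and $-a-2$. The rest of $X(M)$ has at most $2a+1$ cohomology groups,
each a sum of at most $a$ copies of $k=\cone(u)$. In the same way
$\Perf(A\otimes L)$ contains the families of $L$--modules of bounded
rank.

Evaluation on $J$ therefore maps \eqref{Etower} to the localization
sequence
\[
\Tors\otimes A\longrightarrow\Perf(A\otimes R)\longrightarrow
\Perf(A\otimes L).
\]
Let $e:\Gamma_n/\Gamma_{n+1}\to\Perf(A)$ be evaluation followed by
$\omega$. By Lemma~\ref{Llayer} its source is $\Perf(\Lambda)$, and
its composite with $\Perf(A)\to\Perf(\Lambda)$ is an equivalence.
Theorem~\ref{Tdev} now shows that
\[
e:K_{-1}\big(\cC'\otimes(\Gamma_n/\Gamma_{n+1})\big)\longrightarrow
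K_{-1}(\cC'\otimes A)
\]
is an isomorphism.

The family $(M)_{M\in J}$ has bounded rank, so it is an object $M_J$
of $\cC\otimes A\otimes L$. The evaluation of $Y_n$ on $J$ is that of
$Fq$, namely $F(M_J)$. By the naturality of boundary maps
\[
e\,\partial[Y_n]=F\big(\omega\,\partial[M_J]\big),
\]
and this is zero by Lemma~\ref{Lbase}. Hence $\partial[Y_n]=0$, and
Reminder~\ref{RK}(v) provides the lift.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tlat}]
Starting with $Y_0=Fq$, Lemma~\ref{Lstep} produces an object $(Y_n)$
of $\lim_n(\cC'\otimes\cT_n)$. Let $\cP_n\subset\cP$ be the thick
subcategory generated by the $y(M)$ with $M\in I_n$, so that $\cP$ is
the union of the $\cP_n$. Restriction to $\cP_n$ kills $\Gamma_n$. It
induces functors $\cT_n\to\Fun(\cP_n,\Perf(R))$, compatible with each
other and with inverting $u$. In the limit $(Y_n)$ gives a functor
$\cP\to\cC'\otimes R$ lifting $Fq$. Thus $Fq$ lifts to
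$\cC'\otimes\cT^{\mathrm{all}}$, and its boundary in
$K_{-1}(\cC'\otimes\Gamma^{\mathrm{all}})$ is zero.

It remains to make the width uniform. Let $\widehat\cN$ be the
category of functors $X$, from $\cP$ to all $R$--modules, for which
every $H^iX(M)$ is finite-dimensional. We apply Lemma~\ref{Lswindle}
to it twice, with the endofunctors $\bigoplus_{i\geq0}\Sigma^{\pm2i}$.
First let $\cN^-$ and $\cN^+$ consist of the $X$ for which each $X(M)$
is bounded above, respectively below. The intersection is
$\Gamma^{\mathrm{all}}$. Then require the bounds to be independent of
$M$. The intersection is now $\Gamma^{\mathrm{unif}}$. The category
$\widehat\cN$ is the same both times, so the naturality in the lemma
shows that
\[
K(\cC'\otimes\Gamma^{\mathrm{unif}})\longrightarrow
K(\cC'\otimes\Gamma^{\mathrm{all}})
\]
is an equivalence. Hence the boundary of $Fq$ vanishes already in
$K_{-1}(\cC'\otimes\Gamma^{\mathrm{unif}})$. By Reminder~\ref{RK}(v),
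$Fq$ lifts to $\cC'\otimes\cT^{\mathrm{unif}}$.
\end{proof}

\section{More about the scope of the theorems}

\begin{remark}
The ambient category of Theorem~\ref{T1}(ii) has an explicit shape.
The proof of Lemma~\ref{Ldense}(i) still works if we allow only the
categories glued from finitely many copies of $\Ac$ and $\Perf(k)$, so
the category $\cE$ may be taken to be of this kind. The category $\Ac$
and its $t$--structure exist for every $\cC$. The hypothesis
$K_{-1}(\cC)=0$ is used only to produce the functor
$\rho:\Ac\to\cC$ along which the pieces are glued.
\end{remark}

\begin{remark}
Corollary~\ref{C3} restricts any search for further obstructions. If a
smooth and proper category with $K_{-1}=0$ has no bounded
$t$--structure, this cannot be detected by any necessary condition
that is inherited by admissible subcategories.

Our arguments do not decide when the ambient category can be chosen
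smooth and proper. Nor do they reach categories which are not
dualizable: the identity $\Fun(\cC,-)=\cC\op\otimes(-)$ is essential
both in Lemma~\ref{Ldense} and in Lemma~\ref{Lasym}.
\end{remark}

\end{document}
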